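\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sn}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\jz}{\langle\zeta\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\arcosh}{arcosh}
\title[Minimal submanifolds with two ends]{Complete minimal submanifolds with two ends and arbitrary first Betti number}
\author{Claude}
\date{Autonomous unpublished manuscript}
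\begin{document}

\begin{abstract}
For $n\ge3$, Schoen's theorem says that the catenoid is the only complete connected minimal hypersurface of $\R^{n+1}$ with finite total curvature and two ends. We show that infinitely many topological types occur in codimension two. For every $n\ge3$ and $k\ge1$ we construct complete embedded minimal $n$-submanifolds of $\R^{n+2}$ with finite total curvature, two ends and free fundamental group of rank $k$. They are nonorientable. The same manifolds occur in $\R^{2n}$ with ends asymptotic to two transverse planes, so Lawlor necks are not the only smooth minimal desingularizations of transverse pairs. We also determine which pairs of $n$-planes in $\R^{n+2}$ occur as ends, and we embed every twice punctured closed nonorientable surface minimally in $\R^4$ with two planar ends.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
Consider a complete connected minimal immersion $i:M^n\to\R^{n+p}$, $n\ge3$, whose total curvature $\int_M|A|^n\dd\mu$ is finite. Anderson \cite{Anderson} proved that $M$ has finitely many ends, and that it is a plane if it has only one. So the first nontrivial case is that of two ends. For $p=1$, Schoen \cite{Schoen} showed that the catenoid is then the only example. In arbitrary codimension, Zhou \cite{Zhou} recently obtained the sharp bound
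\begin{equation}\label{eq:zhou}
 \int_M|A|^n\dd\mu\ge\gamma_n(b_1+e-1),
\end{equation}
where $e$ is the number of ends, $b_1=\dim H_1(M;\Z_2)$, and $\gamma_n$ is the total curvature of the catenoid. Zhou also showed that total curvature $\gamma_n$ characterizes the catenoid, by reducing the codimension to one and applying Schoen's theorem. This leaves the question of how much two ends alone determine when $p\ge2$.

The classical examples in higher codimension are the Lawlor necks in $\R^{2n}$ \cite{Lawlor}. Like the catenoid they are diffeomorphic to $\Sn^{n-1}\times\R$, and their asymptotic planes satisfy equality in the angle criterion for area minimization. Imagi, Joyce and Oliveira dos Santos \cite{IJS} proved their uniqueness among exact special Lagrangians. After work of Jooho Lee \cite{Lee}, Li and Wang \cite{LiWang} showed that a stationary integral cycle asymptotic to such a pair of oriented planes is a Lawlor neck or the pair itself. For surfaces in $\R^4$, Jaehoon Lee \cite{JLee} asked whether two embedded planar ends allow positive genus, and excluded tori. Surfaces of density two at infinity have been classified by Edelen, Franco Reyna and Minter \cite{EFM} in the area-minimizing case, and by Bi \cite{Bi} in $\R^3$. All these results point towards rigidity. Here we show that two ends do not even bound the topology.

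Let $N^n_k$ be the connected sum of $k$ copies of the nonorientable $\Sn^{n-1}$-bundle over $\Sn^1$. We call two affine $n$-planes in $\R^{n+2}$ \emph{skew} if they are disjoint and not parallel. Such a pair has exactly one nonzero principal angle $\alpha\in(0,\pi/2]$, which determines it up to similarity.

\begin{theorem}\label{main1}
Let $n\ge3$ and $k\ge1$. There is $\alpha_0=\alpha_0(n,k)>0$ such that the following hold for $0<\alpha<\alpha_0$.
\begin{enumerate}
\item[(a)] Any two skew $n$-planes in $\R^{n+2}$ with angle $\alpha$ are the asymptotic planes of a complete, properly embedded minimal submanifold of finite total curvature which is diffeomorphic to $N^n_k$ minus two points.
\item[(b)] The same manifold has a complete, proper minimal embedding in $\R^{2n}$ with finite total curvature, whose two asymptotic planes are transverse and have $\alpha$ as a principal angle.
\end{enumerate}
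\end{theorem}

\begin{remark}
(1). By the theorems of Anderson and Schoen, neither the number of ends nor the codimension in (a) can be lowered.

(2). The examples have $b_1=k$, so their total curvature is at least $(k+1)\gamma_n$ by \eqref{eq:zhou}. All their volume ratios are at most $2$. Hence total curvature is not bounded above in terms of $e$, and the curvature bound in the finiteness theorem of Ding and Zhang \cite{DingZhang} is needed already at volume ratio $2$.

(3). Our proof needs a small angle, depending on $k$. We do not know whether an \emph{orientable} example with two ends must be diffeomorphic to $\Sn^{n-1}\times\R$.
\end{remark}

If the topology is not prescribed, no restriction on the angle is needed.

\begin{theorem}\label{main2}
Let $n\ge3$. Two affine $n$-planes in $\R^{n+2}$ are the asymptotic planes of a complete connected minimal immersion with finite total curvature and two ends if and only if they are disjoint.
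\end{theorem}

For surfaces we can prescribe the topology together with an arbitrary angle.

\begin{theorem}\label{main3}
For every $k\ge1$ and $\alpha\in(0,\pi/2]$ there is a complete, properly embedded minimal surface in $\R^4$ with finite total curvature and two planar ends, which is diffeomorphic to the connected sum of $k$ projective planes minus two points. Its asymptotic planes have principal angles $\alpha'$ and $\alpha$, with $0<\alpha'<\alpha$.
\end{theorem}

Minimal punctured projective planes go back to Oliveira \cite{Oliveira}, and we make no claim of novelty for $k=1$ in Theorem~\ref{main3}.

The submanifolds of Theorem~\ref{main1} are invariant under $O(n-1)$. They consist of two nearly flat sheets, joined along an $(n-2)$-sphere like the two branches of a square root. The sheets carry the same orientation, so a catenoidal neck between them makes the manifold nonorientable. We insert $\lfloor k/2\rfloor$ necks, each close to the product of $\Sn^{n-2}$ with a small two-dimensional catenoid. When $k$ is odd we also insert a family of crosscaps along the branching sphere. In conformal coordinates on the orbit space the necks become slits, and the coordinate functions solve mixed boundary problems. We solve a modified harmonic map system which is regular on the axis of rotation. A Liouville argument shows that the solution is conformal once finitely many residues vanish. To leading order, this places the necks at the zeros of a Hermite polynomial.

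Several ideas have earlier sources. Balancing small necks follows Traizet \cite{Traizet}, and Hermite polynomials appear in a similar role in Traizet and Weber \cite{TW}. Two-valued harmonic functions were obtained from degenerating Lawlor necks by Yan \cite{Yan}. Theorem~\ref{main2} uses Lawlor's ansatz of evolving ellipsoids, and its examples are analogues of the annuli of Hoffman and Osserman \cite{HO}. For Theorem~\ref{main3} we extremize an energy over conformal structures and exclude degeneration by a strict improvement, in the spirit of Fraser and Schoen \cite{FS}. For closed nonorientable minimal surfaces in $\Sn^4$, see Karpukhin, Kusner, McGrath and Stern \cite{KKMS}.

Section~\ref{sec:prelim} contains the facts about ends, the reduction to two variables and the local theory of mixed boundary conditions. Section~\ref{sec:linear} estimates the linear problems on the slit half-plane. Section~\ref{sec:nonlinear} proves Theorem~\ref{main1}, and Section~\ref{sec:angles} proves Theorems~\ref{main2} and~\ref{main3}.

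\section{Preliminaries}\label{sec:prelim}
We use the standard $L^q$ and Schauder estimates \cite{GT} freely. These include the $C^{1,\gamma}$ estimates for equations in divergence form with $C^\gamma$ coefficients.

\subsection{Ends and embeddedness}
An end is \emph{asymptotic} to an affine plane $P$ if it is the graph, over an exterior domain in $P$, of a function which tends to zero together with its gradient.

\begin{theorem}[Anderson, Schoen]\label{thm:known}
Let $M^n\to\R^{n+p}$, $n\ge3$, be a complete connected minimal immersion of finite total curvature. Then it is proper and has finitely many ends, each asymptotic to an affine $n$-plane. If $p=1$ and there are two ends, it is a catenoid.
\end{theorem}

See \cite{Anderson}, \cite[Proposition~3 and Theorem~3]{Schoen}, and \cite[Section~3]{DingZhang} for the expansion of the ends in higher codimension.

\begin{lemma}\label{lem:density}
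Suppose that a stationary integral $n$-varifold in Euclidean space is, outside a compact set, the sum of two graphs asymptotic to planes $P_+$ and $P_-$. If it has a point of density at least two, then its support is $P_+\cup P_-$.
\end{lemma}
\begin{proof}
The density at infinity is two. By the monotonicity formula \cite{Simon}, the varifold is a cone with vertex at the given point. So it equals its blow-down, which is the sum of the planes through that point parallel to $P_+$ and $P_-$. Since the graphs are asymptotic to $P_\pm$, these planes are $P_\pm$.
\end{proof}

\subsection{Reduction to two variables}
Let $n\ge3$, $m=n-2$ and $\zeta=s+it$. Unless indicated otherwise, $\dv$ and $\Delta$ are taken in the $\zeta$-plane. A parameter $\sigma\in\{0,1\}$ distinguishes parts (a) and (b) of Theorem~\ref{main1}. To a map $X(\zeta)=(r,u,v,z)$ with $r>0$ we associate
\begin{equation}\label{eq:ansatz}
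 F(\zeta,\theta)=
 \begin{cases}
 (r\theta,u,v,z)\in\R^{n-1}\times\R^3,&\sigma=0,\\
 (re^{iz}\theta,u,v)\in\C^{n-1}\times\R^2,&\sigma=1,
 \end{cases}
 \qquad\theta\in\Sn^m.
\end{equation}
The induced metric is $X^*g_\sigma+r^2g_{\Sn^m}$, where $g_\sigma=dr^2+du^2+dv^2+r^{2\sigma}dz^2$. Derivatives of $X$ are measured in $g_\sigma$.

Suppose that $X$ is conformal, so that its conformal factor is $|X_s|^2$. Since $\Delta_{\Sn^m}\theta=-m\theta$, the coordinates of $F$ are harmonic exactly when
\begin{gather}
 \dv(r^m\nabla u)=\dv(r^m\nabla v)=\dv(r^{m+2\sigma}\nabla z)=0,\label{eq:linear}\\
 \dv(r^m\nabla r)=mr^{m-1}|X_s|^2+\sigma r^{m+1}|\nabla z|^2.\label{eq:radial0}
\end{gather}
The last equation can be written as
\begin{equation}\label{eq:radial}
 r\Delta r=m\bigl(u_s^2+v_s^2+r^{2\sigma}z_s^2-r_t^2\bigr)+\sigma r^2|\nabla z|^2 .
\end{equation}
We shall solve \eqref{eq:linear} and \eqref{eq:radial} first and prove conformality afterwards. Set
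\[
 \phi=|X_s|^2-|X_t|^2,\qquad\psi=2\langle X_s,X_t\rangle .
\]

\begin{lemma}\label{lem:hopf}
If $X$ is a smooth solution of \eqref{eq:linear} and \eqref{eq:radial}, and $r=sf$, then
\begin{equation}\label{eq:hopf}
 \psi_t+\phi_s=-m\frac{f_t}{f}\psi,\qquad
 \psi_s+\frac ms\psi-\phi_t=-m\frac{f_s}{f}\psi+2m\frac{f_t}{f}\phi .
\end{equation}
\end{lemma}
\begin{proof}
Consider the Lagrangian $\frac12r^m|\nabla X|^2$. Its Euler--Lagrange expressions for $u,v,z$ vanish by \eqref{eq:linear}. By \eqref{eq:radial0}, the one for $r$ is
\[
 \dv(r^m\nabla r)-\tfrac m2r^{m-1}|\nabla X|^2-\sigma r^{m+1}|\nabla z|^2=\tfrac m2r^{m-1}\phi .
\]
The divergence of the stress tensor $r^m(\langle X_i,X_j\rangle-\frac12|\nabla X|^2\delta_{ij})$ is this expression times $\nabla r$. Thus
\[
 (r^m\phi)_s+(r^m\psi)_t=mr^{m-1}\phi\, r_s,\qquad
 (r^m\psi)_s-(r^m\phi)_t=mr^{m-1}\phi\, r_t .
\]
Expanding gives \eqref{eq:hopf}.
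\end{proof}

\subsection{Mixed boundary conditions}\label{sec:mixed}
Let $\rho>0$ be of class $C^{2/3}$ and even in $t$. Let $w$ be a bounded $H^1$ solution of $\dv(\rho\nabla w)=0$ in an upper half-disc centered at a real point $p$. We say that $w$ \emph{switches} at $p$ if it vanishes on the real axis on one side of $p$ and satisfies the Neumann condition on the other.

Put $\zeta=p+\xi^2$ and extend $w$ across the two axes of the $\xi$-plane, oddly across the Dirichlet side and evenly across the Neumann side. The equation is conformally invariant, so the extension is $C^{1,2/3}$ in $\xi$. Hence there is a number $a_p(w)$ with
\begin{equation}\label{eq:switch}
\begin{aligned}
 w&=a_p(w)\re\sqrt{\pm(\zeta-p)}+O(|\zeta-p|^{5/6}),\\
 (w_s-iw_t)^2&=\pm\frac{a_p(w)^2}{4(\zeta-p)}+O(|\zeta-p|^{-2/3}).
\end{aligned}
\end{equation}
The sign is $+$ when the Neumann side is on the right. By the same estimate, $a_p(w)$ is continuous under convergence of $p$ and uniform convergence of $w$, as long as $\log\rho$ stays bounded in $C^{2/3}$. Scaling gives
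\begin{equation}\label{eq:L3}
 \|\nabla w\|_{L^3(B^+_\delta(p))}\le C\delta^{-1/3}\sup_{B^+_{2\delta}(p)}|w|\qquad(\delta\le1).
\end{equation}
This bound also holds on half-discs without a switch and on interior discs.

\section{Linear problems on a slit half-plane}\label{sec:linear}
Fix $n\ge3$, $k\ge1$ and $\sigma$. For a small angle $\alpha=2\beta$ put
\[
 \eps=\sin\beta,\qquad\Lambda=\log(1/\eps),\qquad s_*=\sqrt{m/n},\qquad\jz=1+|\zeta| .
\]
Let $H=\{s>0\}$ and $Q=\{s>0,\ t>0\}$. Functions on $Q$ are extended to $H$ evenly in $t$, unless another reflection is specified. For $N\ge3$ we also view them as functions on $\R^N=\R^{N-1}\times\R$, with $s$ the distance to the last coordinate axis.

\subsection{Weights and slits}
Let $D_\lambda=\{2^{-\lambda}s_*<s<1+\lambda,\ |t|<\lambda\}$. Let $\mathcal G$ be the set of functions $g$ on $H$, even in $t$, such that
\[
 \|g\|_*:=\|g\|_{L^{3/2}(D_1)}+\|g\|_{L^3(D_2\setminus D_1)}+\|\jz^5g\|_{L^\infty(H\setminus D_2)}\le\eps .
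\]
For $g\in\mathcal G$, let $f$ solve $\Delta_{\R^4}f=g$ with $f\to1$ at infinity, and put $r=sf$. Then $\Delta r=sg$.

For $\zeta,\zeta'\in D_4$, let $x\in\R^N$ lie over $\zeta$ and let $x'$ run over the sphere above $\zeta'$. Integration over this sphere gives
\begin{equation}\label{eq:kernels}
 \int|x-x'|^{2-N}\le C\log\Bigl(2+\frac1{|\zeta-\zeta'|}\Bigr),\qquad
 \int|x-x'|^{1-N}\le\frac C{|\zeta-\zeta'|}.
\end{equation}
So the Newtonian potential satisfies $|f-1|\le C\eps\jz^{-2}$. We apply interior estimates in the plane on $D_4$, and in $\R^4$ elsewhere. With the Sobolev embeddings they give
\begin{gather}
 \|f-1\|_{W^{2,3/2}(D_3)}+\|\nabla f\|_{L^6(D_3)}+\|f-1\|_{C^{2/3}(H)}\le C\eps,\label{eq:f-in}\\
 |f-1|+\jz|\nabla f|+\jz^{4/3}[\nabla f]_{1/3}\le C\eps\jz^{-2}\quad\text{off }D_{3/2}.\label{eq:f-out}
\end{gather}
The H\"older seminorm is taken on balls of radius $c\jz$, and \eqref{eq:f-out} holds up to the axis $s=0$.

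Let $l=\lfloor k/2\rfloor$. The slits depend on $k$ parameters
\[
 \tau=(y_1,\dots,y_l,\eta_1,\dots,\eta_l,\eta_0),\qquad y_1<\dots<y_l,\quad\eta_j>0,
\]
where $\eta_0$ is present only for odd $k$. Define $I_j=(s_j-d_j,s_j+d_j)$ by
\begin{equation}\label{eq:slits}
 s_j=s_*+\frac{y_j}{\sqrt\Lambda},\quad d_j=\frac{\eps\eta_j}{\Lambda}\quad(1\le j\le l),\qquad
 d_0=\eps^2\eta_0,\quad s_0=1-d_0 .
\end{equation}
For even $k$ we set $d_0=0$ and omit the index $j=0$. Put $I=\bigcup_jI_j$ and $p_0=1-2d_0$.

The parameter $\tau$ ranges over a compact set $K$, chosen in Section~\ref{sec:fixed} independently of $\eps$. We always take $\eps$ small. All constants and error terms are uniform in $(g,\tau)\in\mathcal G\times K$.

\subsection{Three harmonic functions}
Let $L_Nw=\dv_{\R^N}(f^{N-2}\nabla w)$, so that $s^{N-2}L_Nw=\dv(r^{N-2}\nabla w)$. We define continuous functions $U,V,Z\in H^1_{\rm loc}$ as follows. Each vanishes on the given part of the real axis and solves the given equation elsewhere.
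\[
\begin{array}{c|c|c|c}
 &\text{equation}&\text{zero set}&\text{at infinity}\\\hline
 U&L_nU=0&[0,\infty)\setminus I&U-|t|\to0\\
 V&L_nV=0&\overline I\cup[1,\infty)&V-|t|\to0\\
 Z&L_{n+2\sigma}Z=0&[0,1]&Z\to1
\end{array}
\]
By evenness they satisfy the Neumann condition on the rest of the real axis. They are unique by the maximum principle. Let $U^0$ and $V^0$ be defined like $U$ and $V$, but with zero sets $[0,\infty)$ and $[p_0,\infty)$.

The Green function of $L_N$ on any domain is at most $C|x-x'|^{2-N}$ \cite{LSW}. By \eqref{eq:kernels}, the Green potential $w$ of a source $G$ therefore satisfies
\begin{equation}\label{eq:green}
 |w|\le C\jz^{-1/2}\bigl(\|G\|_{L^2(D_3)}+\|\jz^3G\|_{L^\infty(H\setminus D_3)}\bigr).
\end{equation}
Since $L_nt=\partial_t(f^m-1)$, this and the $C^{1,2/3}$ estimate show that $U^0$ exists and
\begin{equation}\label{eq:U0}
 |U^0-t|\le C\eps\jz^{-1/2},\qquad|\nabla(U^0-t)|\le C\eps\qquad\text{in }Q .
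\end{equation}
Thus $L_nU^0$ is a positive measure of bounded density on $\{t=0\}$. Each of $U,V,V^0$ is the sum of $U^0$ and the Green potential of this measure in its own domain. Finally, $1-Z$ is the capacitary potential of a flat ball. In particular all these functions exist and are nonnegative.

Let $V_*$ and $Z_*$ be the functions $V^0$ and $Z$ for $f=1$ and $p_0=1$. The trace of $V_*$ on $\R^{n-1}$ solves $(-\Delta)^{1/2}w=1$ in the unit ball and vanishes outside it. By Getoor's formula \cite{Getoor},
\begin{equation}\label{eq:getoor}
 V_*(s,0)=c_n\sqrt{1-s^2}\quad(0\le s\le1),\qquad c_n>0 .
\end{equation}

\begin{lemma}\label{lem:basic}
The following estimates hold in $Q$.
\begin{enumerate}
\item[(i)] $|U-t|\le C\eps\jz^{-1/2}$, $|V-t|\le C\jz^{-1/2}$ and $|Z-1|\le C\jz^{-1-2\sigma}$.
\item[(ii)] $0\le U\le C(t+d_j)$ on a disc of fixed radius about $s_j$.
\item[(iii)] The norms of $\nabla(U-t)$, $\eps\nabla V$ and $\eps\nabla Z$ in $L^3(D_1\cap Q)$ are at most $C\eps^{2/3}\Lambda^{1/3}$.
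\item[(iv)] $|V^0-V_*|+|Z-Z_*|\le C\eps$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $w=U-U^0\ge0$ and $M_j=\sup_{I_j}w$. Let $\omega_j$ be the $L_n$-harmonic measure of $I_j$ in the upper half-space. Then $w\le\sum M_j\omega_j$. The Green function bound and the boundary gradient estimate show that the Poisson kernel is at most $C|x-x'|^{1-n}$ on bounded sets. So \eqref{eq:kernels} gives $\omega_j\le Cd_j/|\zeta-s_j|$ on $D_3$.

Fix $L$ so large that $\omega_j\le\frac12$ on the circle $|\zeta-s_j|=Ld_j$. For $i\ne j$, we have $\omega_i\le Cd_i\sqrt\Lambda$ on the half-disc of radius $c/\sqrt\Lambda$ about $s_j$, and $\omega_i$ vanishes on its diameter. Hence $\omega_i\le Cd_i\Lambda t\le d_j$ on that circle. Inside the circle, the Green potential of a bounded density on $I_j$ is at most $Cd_j$. The maximum principle gives
\[
 M_j\le\tfrac12M_j+d_j\sum_iM_i+Cd_j .
\]
Therefore $M_j\le Cd_j$, and
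\[
 0\le U-U^0\le C\sum_id_i\min\Bigl\{1,\frac{d_i}{|\zeta-s_i|}\Bigr\}\quad\text{on }D_3 .
\]
The right side is at most $Cd_j$ on a disc of fixed radius about $s_j$. For $j=0$ this uses $d_i^2\le Cd_0$. Together with \eqref{eq:U0} this proves (ii). Off $D_3$ we have $w\le C\eps\jz^{2-n}$, because $w$ is the potential of a measure of mass at most $C\eps$. This gives the bound for $U$ in (i). The bounds for $V$ and $Z$ follow directly from their descriptions as potentials.

For (iii), cover $B_{2d_j}(s_j)$ by boundedly many discs of radius comparable to $d_j$ and apply \eqref{eq:L3}. On this set the $L^3$ norm of $\nabla(U-t)$ is at most $Cd_j^{2/3}$. For $j\ge1$, that of $\nabla V$ is at most $Cd_j^{-1/3}$. Outside the discs just used, the gradient estimates give
\[
 |\nabla w|\le C\sum_j\frac{d_j}{|\zeta-s_j|},\qquad
 |\nabla V|\le\frac C{|\zeta-p_0|^{1/2}}+\sum_{j\ge1}\frac C{|\zeta-s_j|}.
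\]
Also $|\nabla Z|\le C|\zeta-1|^{-1/2}$ on $D_1$. Integration proves (iii).

For (iv), let $V_1(\zeta)=p_0V_*(\zeta/p_0)$. Then $|V_1-V_*|\le C\sqrt{d_0}\le C\eps$. The difference $V^0-V_1$ vanishes on $[p_0,\infty)$ and at infinity. Elsewhere it satisfies $L_n(V^0-V_1)=-\nabla f^m\cdot\nabla V_1$. Since $\nabla V_1$ is bounded in $L^3(D_3)$ and bounded pointwise off $D_3$, \eqref{eq:f-in}, \eqref{eq:f-out} and \eqref{eq:green} give $|V^0-V_1|\le C\eps$. The same argument applies to $Z-Z_*$.
\end{proof}

\subsection{The coefficients at the ends of the slits}
Put $\widetilde U=r^{m/2}U$ and $\widetilde V=r^{m/2}V$. In $D_3$ they satisfy the same boundary conditions as $U$ and $V$. Off their zero sets they are weak solutions of
\begin{equation}\label{eq:liouville}
 \Delta w=\Pi w,\qquad\Pi=r^{-m/2}\Delta r^{m/2}=\frac{m(m-2)}{4s^2}+\Pi_1 .
\end{equation}
By \eqref{eq:f-in}, $\|\Pi_1\|_{L^{3/2}(D_3)}\le C\eps$. We continue to write $a_p(w)$ when the first expansion in \eqref{eq:switch} holds with error $o(|\zeta-p|^{1/2})$, and we set
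\[
 c_j^\pm(w)=\sqrt{d_j/2}\;a_{s_j\pm d_j}(w).
\]

When working near a single slit, we translate $s_j$ to $0$ and write $d=d_j$ and $R=1/\Lambda$. Let $S=\sqrt{\zeta^2-d^2}$, with $S\sim\zeta$ at infinity. The harmonic function $\im S$ has the boundary conditions of $U$. The harmonic functions $\re\arcosh(\zeta/d)$ and $\re S$ have those of $V$ near a slit with $j\ge1$. Their coefficients are
\begin{equation}\label{eq:models}
 c^\pm(\im S)=d,\qquad c^\pm(\re\arcosh(\zeta/d))=1,\qquad c^\pm(\re S)=\pm d .
\end{equation}

\begin{lemma}\label{lem:coeff}
Let $w\in H^1(B_R^+)$ solve $\Delta w=G\in L^{3/2}$ and have coefficients $c^\pm$ at $\pm d$. Suppose $|w|\le E$ for $R/2\le|\zeta|\le R$. If $w$ is Dirichlet on $(-d,d)$ and Neumann on the rest of the diameter, then
\[
 |c^++c^-|\le C\Bigl(E+\int\frac{|G||\zeta|}{|S|}\Bigr),\qquad
 |c^+-c^-|\le Cd\Bigl(\frac ER+\int\frac{|G|}{|S|}\Bigr).
\]
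If the two boundary conditions are exchanged, then
\[
 |c^++c^-|\le Cd\Bigl(\frac ER+\int\frac{|G|}{|S|}\Bigr),\qquad
 |c^+-c^-|\le Cd^2\Bigl(\frac E{R^2}+\int\frac{|G|}{|S|(|\zeta|+d)}\Bigr).
\]
\end{lemma}
\begin{proof}
For the four inequalities, in order, let $\mathcal K$ be
\[
 \re(\zeta/S),\qquad\re(d/S),\qquad-\im(d/S),\qquad-\im(\zeta/S-1).
\]
In each case $\mathcal K$ is harmonic and has the boundary conditions of $w$. Use polar coordinates $(\delta,\vartheta)$ at an endpoint, with $\vartheta$ measured from the Neumann side. The leading term of $\mathcal K$ there is $\pm\sqrt{d/2}\,\delta^{-1/2}\cos(\vartheta/2)$. The sign is negative only at $-d$ in the second and fourth cases.

Let $\chi$ be a radial cutoff supported in $B_R$ and equal to one on $B_{R/2}$. Apply Green's identity to $w$ and $\chi\mathcal K$, with further radial cutoffs at $\pm d$ whose radii tend to zero. Since $\int_0^\pi\cos^2(\vartheta/2)\dd\vartheta=\pi/2$, we obtain
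\[
 \frac\pi2|c^+\pm c^-|=\Bigl|\int_{B_R^+\setminus B_{R/2}}w\,\Delta(\chi\mathcal K)-\int_{B_R^+}\chi\mathcal K G\Bigr| .
\]
The inequalities follow. For the last one, use $\zeta/S-1=d^2/(S(\zeta+S))$ and $|\zeta+S|\ge\max\{|\zeta|,d\}$.
\end{proof}

Let $W=s^{m/2}V_*$. By \eqref{eq:getoor}, the restriction of $W$ to the real axis has a nondegenerate maximum at $s_*$:
\begin{equation}\label{eq:W}
 W_*:=W(s_*)>0,\qquad W_s(s_*)=0,\qquad W_{ss}(s_*)=-\tfrac{n^2}2W_* .
\end{equation}

\begin{proposition}\label{prop:coeff}
For every slit,
\begin{equation}\label{eq:cU}
 c_j^\pm(\widetilde U)=s_j^{m/2}d_j(1+o(1)),\qquad(c_j^+-c_j^-)(\widetilde U)=O(d_j^2)
\end{equation}
as $\eps\to0$. For $1\le j\le l$,
\begin{align}
 (c_j^++c_j^-)(\widetilde V)&=\frac{2W_*+o(1)}\Lambda,\label{eq:cV1}\\
 (c_j^+-c_j^-)(\widetilde V)&=\frac{2W_*d_j}{\sqrt\Lambda}\Bigl(-\frac{n^2}2y_j+\sum_{\substack{1\le i\le l\\ i\ne j}}\frac1{y_j-y_i}+o(1)\Bigr).\label{eq:cV2}
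\end{align}
Moreover $a_{p_0}(V)\to\sqrt2\,c_n$ and $a_1(Z)\to a_1(Z_*)>0$.
\end{proposition}
\begin{proof}
We use the elementary bounds
\[
 \int_{B_R}\frac1{|S|}\le CR,\qquad\Bigl\|\frac1S\Bigr\|_{L^3(B_R)}\le Cd^{-1/3},\qquad
 \Bigl\|\frac{|\zeta|+d}S\Bigr\|_{L^3(B_R)}\le CR^{2/3}.
\]

\emph{The function $U$.} Apply Lemma~\ref{lem:coeff} to $w=\widetilde U-s_j^{m/2}\im S$. By Lemma~\ref{lem:basic} and \eqref{eq:liouville}, we may take $E=CR^2$, and $|G|\le C(1+|\Pi_1|)(|\zeta|+d)$. H\"older's inequality gives
\[
 |(c^++c^-)(w)|\le CdR,\qquad|(c^+-c^-)(w)|\le Cd^2(1+\eps d^{-1/3})\le Cd^2,
\]
because $d\ge c\eps^2$. With \eqref{eq:models} this proves \eqref{eq:cU}.

\emph{The size of $V^0-V$.} In the rest of the proof all indices lie in $\{1,\dots,l\}$. Fix a disc $B\subset D_1$ centered at $s_*$ whose closure misses $[1,\infty)$. Since $V\ge0$ vanishes on the slits, it is a subsolution across them. So in $B$,
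\[
 \Delta\widetilde V=\Pi\widetilde V+2\pi\sum_j\nu_j,
\]
where $\nu_j\ge0$ is a measure on $\overline I_j$. Let $q_j$ be its mass.

The function $V^0-V\ge0$ minimizes $\int_Hr^m|\nabla w|^2$ among functions which equal $V^0$ on these slits and vanish on $[p_0,\infty)$. Its energy is $2\pi\sum_j\int r^{m/2}V^0\dd\nu_j$, and $V^0\ge c$ on $B$. As a competitor, take $V^0$ times the maximum of the logarithmic cutoffs about the points $s_j$ between radius $d_j$ and a fixed radius. Its energy is $O(1/\Lambda)$. Hence $q_j\le C/\Lambda$. The Green function bound and \eqref{eq:kernels} now give
\begin{equation}\label{eq:small}
 \|V^0-V\|_{L^4(B)}\le C/\Lambda,\qquad0\le V^0-V\le C/\Lambda\quad\text{on }D_3\setminus B .
\end{equation}
By Lemma~\ref{lem:basic}(iv), $V\to V_*$ and $Z\to Z_*$ uniformly near $\zeta=1$. The last assertion of the proposition follows from Section~\ref{sec:mixed} and \eqref{eq:getoor}. The positivity of $a_1(Z_*)$ is Hopf's lemma in the variable $\xi$.

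\emph{The expansion of $V$.} Let $\widetilde V^0=r^{m/2}V^0$. The function
\[
 \widetilde V-\widetilde V^0-\sum_j\int\log|\zeta-x|\dd\nu_j(x)
\]
is $O(1/\Lambda)$ in $L^4(B)$, and its Laplacian is $\Pi(\widetilde V-\widetilde V^0)$. The logarithmic potential of $\Pi_1(\widetilde V-\widetilde V^0)$ is uniformly $O(\eps)$. The rest of the Laplacian is $O(1/\Lambda)$ in $L^4(B)$ by \eqref{eq:small}. Since $\widetilde V^0=W+O(\eps)$, we obtain
\begin{equation}\label{eq:Vexp}
 \widetilde V=W+\sum_j\int\log|\zeta-x|\dd\nu_j(x)+\mathcal E+O(\eps),\qquad\|\mathcal E\|_{C^1}\le C/\Lambda,
\end{equation}
on the concentric disc of half the radius.

Fix $j$ and put $W_j=W+\sum_{i\ne j}\int\log|\zeta-x|\dd\nu_i(x)$. This function is even in $t$. The slits are at least $c/\sqrt\Lambda$ apart and $q_i\le C/\Lambda$, so $W_j$ is bounded in $C^2(B_R(s_j))$ and $W_j(s_j)=W_*+o(1)$. Average \eqref{eq:Vexp} against the equilibrium measure of $I_j$, whose logarithmic potential equals $\log(d_j/2)$ on $\overline I_j$. This gives
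\begin{equation}\label{eq:q}
 q_j\log(d_j/2)+W_j(s_j)+\mathcal E(s_j)=O(\eps).
\end{equation}
Hence $q_j=(W_*+o(1))/\Lambda$. By \eqref{eq:W},
\[
 b_j:=\partial_sW_j(s_j)=\frac{W_*}{\sqrt\Lambda}\Bigl(-\frac{n^2}2y_j+\sum_{i\ne j}\frac1{y_j-y_i}+o(1)\Bigr).
\]

Now translate $s_j$ to $0$ and apply Lemma~\ref{lem:coeff} to
\[
 w=\widetilde V-q_j\re\arcosh(\zeta/d)-b_j\re S .
\]
On the annulus $R/2\le|\zeta|\le R$ we have $\re\arcosh(\zeta/d)=\log(2|\zeta|/d)+O(\eps)$ and $\re S=\re\zeta+O(\eps)$. So Taylor expansion in \eqref{eq:Vexp}, with \eqref{eq:q}, gives $|w|\le C(R^2+R/\Lambda+\eps)\le C\Lambda^{-2}$ there. Also $|G|\le C(1+|\Pi_1|)$. Therefore
\[
 |(c^++c^-)(w)|\le C\Lambda^{-2},\qquad|(c^+-c^-)(w)|\le Cd\bigl(\Lambda^{-1}+\eps d^{-1/3}\bigr)\le Cd/\Lambda .
\]
With \eqref{eq:models}, this proves \eqref{eq:cV1} and \eqref{eq:cV2}.
\end{proof}

\section{Conformality and proof of Theorem \ref{main1}}\label{sec:nonlinear}

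\subsection{A fixed point}\label{sec:fixed}
For $(g,\tau)\in\mathcal G\times K$ put
\[
 u=U\cos\beta,\qquad v=V\sin\beta,\qquad z=hZ,
\]
with $h$ defined below. There are $k+1$ switching points, namely the endpoints of the slits and the point $1$. At each of them exactly two of $u,v,z$ switch, with opposite Neumann sides, and the third vanishes on both sides. At the $k$ points $p<1$ the two functions are $u$ and $v$. At $p=1$ they are $z$ and a function $w$, where $w=u$ for odd $k$ and $w=v$ for even $k$. We define $h$ by
\begin{equation}\label{eq:tip}
 r(1)^\sigma a_1(z)=a_1(w).
\end{equation}
Proposition~\ref{prop:coeff} gives $c\eps\le h\le C\eps$ in both cases.

\begin{proposition}\label{prop:fixed}
For a suitable $K$ and all small $\eps$, there is $(g,\tau)\in\mathcal G\times K$ such that $X=(r,u,v,z)$ solves \eqref{eq:linear} and \eqref{eq:radial} in $Q$, and
\begin{equation}\label{eq:balance}
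 a_p(u)=a_p(v)\quad\text{at every switching point }p<1 .
\end{equation}
\end{proposition}
\begin{proof}
Equation \eqref{eq:linear} holds by construction. Since $\Delta r=sg$, equation \eqref{eq:radial} says that $g=\hat g$, where
\[
 \hat g=\frac{m(u_s^2+v_s^2+r^{2\sigma}z_s^2-s^2f_t^2)+\sigma r^2|\nabla z|^2}{s^2f}.
\]
We first estimate $\hat g$. Off $D_2$ we apply scaled Schauder estimates in $\R^n$ and $\R^{n+2\sigma}$, using \eqref{eq:f-out}, Lemma~\ref{lem:basic}(i) and local reflection across $t=0$. For a rotation invariant function $w$, the quotient $w_s/s$ is an eigenvalue of the Hessian. Thus, up to the axis,
\[
 \frac{|u_s|+|v_s|+|z_s|}s\le C\eps\jz^{-5/2},\qquad|\nabla z|\le C\eps\jz^{-2-2\sigma}.
\]
So $|\hat g|\le C\eps^2\jz^{-5}$ off $D_2$. On $D_2\setminus D_1$ the functions $u_s$, $\nabla v$, $\nabla z$ are $O(\eps)$, and $f_t^2$ is $O(\eps^2)$ in $L^3$. On $D_1$ we use Lemma~\ref{lem:basic}(iii). Altogether
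\[
 \|\hat g\|_*\le C\eps^{4/3}\Lambda^{2/3}\le\eps,
\]
so $\hat g\in\mathcal G$.

Next we rewrite \eqref{eq:balance}. For $1\le j\le l$ let
\[
 \delta_j^\pm=\eps\,c_j^\pm(\widetilde V)-\cos\beta\;c_j^\pm(\widetilde U).
\]
At each endpoint the two coefficients carry the same factor $r^{m/2}$. Hence \eqref{eq:balance} is equivalent to the vanishing of the vector $\mathcal B_\eps(g,\tau)\in\R^k$ whose components are listed on the left below. By Proposition~\ref{prop:coeff}, they converge uniformly:
\begin{align*}
 \frac{\sqrt\Lambda}{2\eps d_jW_*}(\delta_j^+-\delta_j^-)&\longrightarrow-\frac{n^2}2y_j+\sum_{i\ne j}\frac1{y_j-y_i},\\
 \frac\Lambda{2\eps}(\delta_j^++\delta_j^-)&\longrightarrow W_*-s_*^{m/2}\eta_j,\\
 \frac1\eps\bigl(a_{p_0}(v)-a_{p_0}(u)\bigr)&\longrightarrow\sqrt2\,c_n-\sqrt{2\eta_0}\qquad(k\text{ odd}).
\end{align*}
In the first line, $\widetilde U$ contributes only $O(d_j\sqrt\Lambda/\eps)=O(\Lambda^{-1/2})$.

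Call the limit $\mathcal B(\tau)$. Its first $l$ components form the gradient of
\[
 -\frac{n^2}4\sum_jy_j^2+\sum_{i<j}\log(y_j-y_i).
\]
This function has negative definite Hessian on $\{y_1<\dots<y_l\}$, and it tends to $-\infty$ at the boundary and at infinity. So it has a nondegenerate maximum, given classically by the rescaled zeros of the $l$th Hermite polynomial. Therefore $\mathcal B$ has a zero $\tau_*$ at which $J=D\mathcal B(\tau_*)$ is invertible. Let $K$ be a closed ball about $\tau_*$, so small that $\tau\mapsto\tau-J^{-1}\mathcal B(\tau)$ maps $K$ into the ball of half the radius. For small $\eps$, the map
\begin{equation}\label{eq:map}
 (g,\tau)\longmapsto\bigl(\hat g,\ \tau-J^{-1}\mathcal B_\eps(g,\tau)\bigr)
\end{equation}
sends $\mathcal G\times K$ to itself.

Fix such an $\eps$. In the weak topology of $L^{3/2}(H)$, the convex set $\mathcal G$ is compact and metrizable. Suppose $(g_i,\tau_i)\to(g,\tau)$. Then $f_i\to f$ uniformly and in $H^1_{\rm loc}$. The switching points stay apart, so local estimates, Lemma~\ref{lem:basic}(i) and uniqueness show that $U_i,V_i,Z_i$ converge locally uniformly to $U,V,Z$. Their coefficients converge by Section~\ref{sec:mixed}. Their gradients converge pointwise in $Q$ and are bounded in $L^3_{\rm loc}$. Hence $\hat g_i\to\hat g$ in $L^1_{\rm loc}$, and so weakly in $\mathcal G$. Thus \eqref{eq:map} is continuous, and the Schauder--Tychonoff theorem gives a fixed point.
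\end{proof}

\subsection{Vanishing of the Hopf differential}

\begin{proposition}\label{prop:conformal}
The map $X$ of Proposition~\ref{prop:fixed} is conformal if $\eps$ is small.
\end{proposition}
\begin{proof}
Near a positive real point which is not a switching point, reflect the vanishing components oddly and the others evenly. The equations are preserved, so the extension is smooth by elliptic regularity. Hence $\phi$ extends evenly and $\psi$ oddly to smooth solutions of \eqref{eq:hopf} on $H$ minus the switching points.

Let $\Phi=\phi-i\psi$. By \eqref{eq:switch}, \eqref{eq:tip} and \eqref{eq:balance}, the simple poles contributed by the two switching components cancel at every switching point. Since $\nabla r\in L^6(D_3)$, it follows that $\Phi\in L^2(D_2)$. A cutoff argument then shows that \eqref{eq:hopf} holds across these points in the sense of distributions. It has the form $|\bar\partial\Phi|\le b|\Phi|$ with $b\in L^6$. Therefore $\Phi\in W^{1,3/2}_{\rm loc}\subset L^6_{\rm loc}$, and then $\Phi\in W^{1,3}_{\rm loc}$. So $\Phi$ is bounded near the switching points.

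It is also bounded near the axis $s=0$. At infinity, in $Q$,
\[
 \nabla r\to(1,0),\qquad\nabla u\to(0,\cos\beta),\qquad\nabla v\to(0,\sin\beta),\qquad r^\sigma\nabla z\to0 ,
\]
so $\Phi\to0$.

Consider the bounded vector field $Y=\psi\,\partial_s-\phi\,\partial_t$ on $\R^n$. The left sides of \eqref{eq:hopf} are its curl and its divergence. Hence
\[
 |\operatorname{curl}Y|+|\dv_{\R^n}Y|\le C|\nabla f||Y| .
\]
This holds in distributions across the axis too, because $Y$ is bounded and the axis has codimension $n-1\ge2$. Thus $\Delta_{\R^n}Y$ is the divergence of a tensor bounded by $C|\nabla f||Y|$. The corresponding Newtonian potential tends to zero at infinity, as does $Y$, so the two agree by Liouville's theorem. Consequently
\[
 |Y(x)|\le C\|Y\|_\infty\int_{\R^n}\frac{|\nabla f(x')|}{|x-x'|^{n-1}}\dd x'\le C\eps\|Y\|_\infty .
\]
For the last inequality we use \eqref{eq:f-out} off $D_3$. On $D_3$ we use \eqref{eq:kernels} and the $L^6$ bound in \eqref{eq:f-in}. For small $\eps$ this forces $Y=0$.
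\end{proof}

\subsection{Proof of Theorem \ref{main1}}\label{sec:assembly}

\begin{proof}[Proof of Theorem~\ref{main1}]
\emph{Reflection.} Let $\Gamma\cong\Z_2\times\Z_2$ be the group which changes the signs of an even number of $u,v,z$. Through \eqref{eq:ansatz} it acts by ambient isometries. The switching points divide the positive real axis into $k+2$ intervals. On each interval exactly two of $u,v,z$ vanish, and this determines an element $\gamma\in\Gamma$. Take four copies $\overline Q\times\{\gamma'\}$, $\gamma'\in\Gamma$, and glue the copies $\gamma'$ and $\gamma'\gamma$ along that interval. Call the resulting surface $\Sigma$, and extend $X$ equivariantly. The boundary of $\Sigma$ lies over $s=0$.

Around a switching point the four copies form a disc with coordinate $\xi$. There $u,v,z$ are $C^1$ and $\nabla_\xi r\in L^6$. Since $X$ is conformal, we may replace $|X_s|^2$ by $\frac12|\nabla X|^2$ in \eqref{eq:radial0}. The system is then conformally invariant, and elliptic regularity shows that $X$ is smooth in $\xi$. By the Hartman--Wintner theorem \cite{HW}, any branch points of $X$ in the interior of $\Sigma$ are isolated and have multiplicity at least two.

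Let $M$ be obtained from $\Sigma\times\Sn^m$ by collapsing the spheres over $\partial\Sigma$, and define $F$ on $M$ by \eqref{eq:ansatz}. Near the collapsed set we use the coordinates $(y,t)=(s\theta,t)\in\R^n$. In these coordinates $F$ is $(fy,u,v,z)$ or $(fe^{iz}y,u,v)$. It is of class $C^{1,1/3}$, and its differential is within $C\eps$ of a linear isometry. So its image is locally a $C^{1,1/3}$ graph, which is minimal off a set of codimension at least two. The graph is then a weak solution of the minimal surface system, and hence smooth \cite{Morrey}.

\emph{The ends.} The four copies are joined in pairs along $(1,\infty)$, so $M$ has two ends. On one of them $u$ and $v$ are odd in $t$, and $z$ is even. By Lemma~\ref{lem:basic}(i), \eqref{eq:f-out} and the gradient estimates, $F$ differs there from an affine isometry by $O(\jz^{-1/2})$, with gradient $O(\jz^{-3/2})$. The other end is its image under $\Gamma$. Thus $F$ is proper, and the ends are asymptotic to
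\[
 P_\pm=
 \begin{cases}
 \{(y,\ t\cos\beta,\ \pm t\sin\beta,\ \pm h)\},&\sigma=0,\\
 \{(e^{\pm ih}y,\ t\cos\beta,\ \pm t\sin\beta)\},&\sigma=1,
 \end{cases}
 \qquad(y,t)\in\R^{n-1}\times\R .
\]
Interior estimates for the minimal surface system give $|A|=O(\jz^{-5/2})$ on the ends. For $\sigma=0$ the planes are skew, with angle $2\beta=\alpha$. A similarity carries them to any other skew pair with this angle. For $\sigma=1$ their principal angles are $2h,\dots,2h,\alpha$, so they are transverse.

\emph{Embeddedness.} The equations hold across any branch points, so $F$ defines a stationary integral varifold. A branch point or a double point would have density at least two. By Lemma~\ref{lem:density}, we would then have $F(M)=P_+\cup P_-$. But $u=0$ and $v>0$ at $\zeta=0$, whereas $u=0$ implies $v=0$ on $P_\pm$. Hence $F$ is a proper embedding. It is therefore complete, and its total curvature is finite by the decay of $A$.

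\emph{Topology.} Adding one point at each end turns $\Sigma$ into a compact surface $\overline\Sigma$. Its boundary is a single circle, made of the four copies of the imaginary half-axis. It has $4$ faces and $2(k+2)+4$ edges. Its vertices are the $k+1$ switching points, two points over $0$ and two over $\infty$. So $\chi(\overline\Sigma)=1-k$.

Since $k\ge1$, all three nontrivial elements of $\Gamma$ occur in the gluing. An orientation would assign signs to the four copies so that any two of them have opposite signs, which is impossible. Hence $\overline\Sigma$ is the boundary connected sum of $k$ M\"obius bands. The manifold $M$ is $\partial(\overline\Sigma\times B^{n-1})$ minus two points. The boundary of the product of a M\"obius band with $B^{n-1}$ is the nonorientable $\Sn^{n-1}$-bundle over $\Sn^1$. Therefore $M$ is diffeomorphic to $N_k^n$ minus two points.
\end{proof}

\section{Arbitrary angles}\label{sec:angles}

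\subsection{Twisted catenoids and the proof of Theorem \ref{main2}}
Let $n\ge3$ and $0<a<1$. Set $a_1=\dots=a_{n-1}=1$ and $a_n=a$. For $t\in\R$ put
\[
 P(t)=\prod_j(a_j+t^2),\qquad T(t)=\Bigl(\frac{P(t)-a-at^2}{t^2}\Bigr)^{1/2},\qquad m_j=\sqrt{a(1-a_j)} .
\]
Then $T^2$ is a polynomial and $T\ge\max\{1,|t|^{n-1}\}$. Define odd functions $\varphi_j$ and $z$, and complex functions $w_j$, by
\[
 \varphi_j'=\frac{m_j}{(a_j+t^2)T},\qquad z'=\frac{\sqrt a}T,\qquad w_j=\sqrt{a_j+t^2}\,e^{i\varphi_j}.
\]
Since $w_j$ is real for $j<n$, the map
\[
 F_a(t,\theta)=(w_1\theta_1,\dots,w_n\theta_n,z),\qquad(t,\theta)\in\R\times\Sn^{n-1},
\]
takes values in $\R^{n-1}\times\C\times\R=\R^{n+2}$.

\begin{proposition}\label{prop:twisted}
The map $F_a$ is a complete minimal embedding with finite total curvature. Its ends are asymptotic to skew planes, and every angle in $(0,\pi/2]$ occurs for some $a$.
\end{proposition}
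\begin{proof}
Let $b_j=(a_j+t^2)^{-1}$, $B=\operatorname{diag}(b_j)$ and $q=\sum b_j\theta_j^2$. The identity $m_j^2+aa_j=a$ gives $|w_j'|^2+(z')^2=b_jP/T^2$. So the induced metric and its volume element are
\[
 \sum_j(a_j+t^2)\,d\theta_j^2+\frac{qP}{T^2}\,dt^2,\qquad\frac{qP}T\dd\theta\dd t .
\]
The gradient of $\theta_j$ is $q^{-1}b_j(qe_j-\theta_jB\theta)$. The field $qe_j-\theta_jB\theta$ has divergence $(b_j-\tr B)\theta_j$ on the round sphere. Therefore
\[
 \Delta_Mz=\frac{T(Tz')'}{qP}=0,\qquad
 \Delta_M(w_j\theta_j)=\frac{\theta_j}{qP}\bigl(T(Tw_j')'-Pb_j(\tr B-b_j)w_j\bigr).
\]
Because $T|w_j|^2\varphi_j'$ is constant, $T(Tw_j')'/w_j$ is real. Using $(tT)^2=P-a-at^2$ and $P'=2tP\tr B$, we find that it equals
\[
 b_j(P\tr B-a)-b_j^2(P-a-at^2+m_j^2)=Pb_j(\tr B-b_j).
\]
So all coordinates are harmonic and $F_a$ is minimal. It is a proper embedding, since $z$ is strictly increasing and its level sets are ellipsoids which tend to infinity.

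As $t\to\pm\infty$, we have $\varphi_n=\pm\Theta/2+O(|t|^{-n})$ and $z=\pm h+O(|t|^{2-n})$, with the corresponding bounds for derivatives. Here $h>0$ and
\[
 \Theta=\int_\R\frac{\sqrt{1-a}}{(1+x^2)\,T(\sqrt a\,x)}\dd x\in(0,\pi).
\]
So the ends are asymptotic to $\R^{n-1}\times\R e^{\pm i\Theta/2}\times\{\pm h\}$, and $|A|=O(|t|^{-n})$. By dominated convergence, $\Theta$ is continuous in $a$, tends to $0$ as $a\to1$, and tends to $\pi$ as $a\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
Disjoint parallel planes are the asymptotic planes of a catenoid. Skew planes are covered by Proposition~\ref{prop:twisted}.

Conversely, suppose that the asymptotic planes of $M$ meet. Assume first that they lie in a hyperplane. An affine function defining this hyperplane is harmonic on $M$ and tends to zero at infinity, so it vanishes on $M$. By Theorem~\ref{thm:known}, $M$ is a catenoid. But the asymptotic planes of a catenoid are disjoint.

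Otherwise the planes meet transversally along an affine subspace of dimension $n-2\ge1$. Far out along this subspace the two ends are $C^1$ close to the planes, so they intersect each other. By Lemma~\ref{lem:density}, the image of $M$ is the union of the two planes. Then $A\equiv0$, so the connected manifold $M$ is a single plane. This is a contradiction.
\end{proof}

\subsection{Surfaces in $\R^4$ and the proof of Theorem \ref{main3}}
For $n=2$ there is no weight, and the slits can be found by minimization. Let $\Omega\subset(-1,1)$ be a finite union of intervals. Define
\[
 \mathcal T(\Omega)=\max_w\Bigl(2\int_\R w(s,0)\dd s-\int_{t>0}|\nabla w|^2\Bigr),
\]
over functions of finite energy on the upper half-plane whose trace vanishes off $\Omega$. Let $w_\Omega$ be the maximizer. Then $\mathcal T(\Omega)=\int w_\Omega(s,0)\dd s$. The function $U_\Omega=t+w_\Omega$ is harmonic, Neumann on $\Omega$ and zero on the rest of the real axis. By the maximum principle $w_\Omega$ increases with $\Omega$. For one interval $(p,q)$ its trace is $\sqrt{(s-p)(q-s)}$. In particular $\mathcal T((-1,1))=\pi/2$.

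Let $\beta=\alpha/2$. For $-1=p_0\le p_1\le\dots\le p_k\le p_{k+1}=1$, let $\Omega_0$ be the union of the intervals $(p_j,p_{j+1})$ with $j$ even, and $\Omega_1$ the union of those with $j$ odd. Put
\[
 \mathcal F(p_1,\dots,p_k)=\cos^2\beta\;\mathcal T(\Omega_0)+\sin^2\beta\;\mathcal T(\Omega_1).
\]

\begin{lemma}\label{lem:min}
The function $\mathcal F$ attains its minimum, and only at points with $p_0<p_1<\dots<p_{k+1}$. At such a point,
\[
 \cos\beta\;a_{p_j}(U_{\Omega_0})=\sin\beta\;a_{p_j}(U_{\Omega_1})\qquad(1\le j\le k).
\]
\end{lemma}
\begin{proof}
Points have zero capacity, so $\mathcal T(\Omega_i)$ is a supremum over functions which vanish near all the $p_j$. Each such function remains admissible when the $p_j$ move slightly. Hence $\mathcal F$ is lower semicontinuous and has a minimum.

For $\Omega'\subset\Omega$ and $w=w_\Omega-w_{\Omega'}$, the Euler--Lagrange equations and the trace inequality give
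\begin{equation}\label{eq:Tdiff}
 c\|w(\cdot,0)\|_{L^8}^2\le\int_{t>0}|\nabla w|^2=\mathcal T(\Omega)-\mathcal T(\Omega')=\int_{\Omega\setminus\Omega'}w\,\partial_tU_{\Omega'}\dd s .
\end{equation}
Suppose that two of the $p_j$ coincide. A coincident pair inside $(-1,1)$ can be moved to $1$ without changing $\Omega_0$ and $\Omega_1$, up to finitely many points. So we may assume $p_k=1$ or $p_1=-1$. We may then transfer an interval of small length $\delta$, at that end of $(-1,1)$, from one of the two sets to the other.

For the set $\Omega$ which loses this interval, $w_\Omega\ge c\sqrt{1-|s|}$ on the interval. By \eqref{eq:Tdiff}, its value of $\mathcal T$ drops by at least $c\delta^{5/4}$. The set $\Omega'$ which gains the interval lies at a positive distance from it, so $\partial_tU_{\Omega'}$ is bounded there. Then \eqref{eq:Tdiff} and H\"older's inequality give $\|\nabla w\|_2^2\le C\delta^{7/8}\|\nabla w\|_2$. So its value of $\mathcal T$ rises by at most $C\delta^{7/4}$. Thus $\mathcal F$ decreases for small $\delta$, and the point was not a minimum.

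When the $p_j$ are distinct, move one of them by the flow of a horizontal vector field which is supported near $p_j$ and equals $\partial_s$ in a smaller neighborhood. After pulling back, $\mathcal T(\Omega_i)$ is the maximum of a smoothly varying, strictly concave quadratic functional on a fixed space. So it is differentiable. Since $|\nabla U_\Omega|^2-1=|\nabla w_\Omega|^2+2\partial_tw_\Omega$, its derivative is minus the inner variation of the Dirichlet integral of $U_{\Omega_i}$. This variation is the flux of the stress tensor through a small semicircle about $p_j$. By \eqref{eq:switch},
\[
 \frac{\partial\mathcal T(\Omega_i)}{\partial p_j}=\pm\frac\pi4\,a_{p_j}(U_{\Omega_i})^2,
\]
with the sign $+$ at right endpoints of $\Omega_i$. The signs for $\Omega_0$ and $\Omega_1$ are opposite, so $\partial\mathcal F/\partial p_j=0$ gives the stated identity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main3}]
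Take a minimum point of $\mathcal F$ and put
\[
 u=U_{\Omega_0}\cos\beta,\qquad v=U_{\Omega_1}\sin\beta,\qquad\kappa=\tfrac2\pi\min\mathcal F .
\]
Comparison with the degenerate configuration $\Omega_1=(-1,1)$ gives $0<\kappa<\sin^2\beta$.

The function $\Psi=(u_s-iu_t)^2+(v_s-iv_t)^2$ is holomorphic, and it is real on the real axis. By reflection, \eqref{eq:switch} and Lemma~\ref{lem:min}, it extends to $\C$ with at most simple poles at $\pm1$ and no other singularities. The Poisson formula gives
\[
 U_\Omega=\im\Bigl(\zeta-\frac{\mathcal T(\Omega)}{\pi\zeta}+O(\zeta^{-2})\Bigr)
\]
at infinity. So $\Psi=-1-\kappa\zeta^{-2}+O(\zeta^{-3})$, and therefore $\Psi=-1-\kappa/(\zeta^2-1)$. It follows that the harmonic map
\[
 X=\bigl(\sqrt{1-\kappa}\;s,\ u,\ v,\ z\bigr),\qquad z=\sqrt\kappa\,\re\sqrt{\zeta^2-1},
\]
is conformal, since $(1-\kappa)+\Psi+\kappa\zeta^2/(\zeta^2-1)=0$.

The points $p_j$ divide the real axis into $k+3$ intervals. On each of them exactly two of $u,v,z$ vanish, and the other two coordinates satisfy the Neumann condition. Glue four copies of the half-plane by the group $\Gamma$, as in Section~\ref{sec:assembly}. Schwarz reflection extends $X$ to a conformal harmonic map on the resulting surface. There are two ends, on which
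\[
 X=\bigl(\sqrt{1-\kappa}\;s,\ t\cos\beta,\ \pm t\sin\beta,\ \pm\sqrt\kappa\;s\bigr)+O(|\zeta|^{-1}).
\]
So the ends are planar and have finite total curvature. Their planes have principal angles $\alpha$ and $\alpha'=2\arcsin\sqrt\kappa\in(0,\alpha)$.

On $\Omega_1$ we have $u=0$ and $v>0$, so the image is not contained in these planes. By Lemma~\ref{lem:density}, $X$ has neither branch points nor double points. It is therefore a proper embedding.

The compactified surface has $4$ faces, $2(k+3)$ edges and $k+4$ vertices, so its Euler characteristic is $2-k$. All three nontrivial elements of $\Gamma$ occur in the gluing, so it is nonorientable. Hence it is the connected sum of $k$ projective planes.
\end{proof}

\end{document}
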